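\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\eps}{\epsilon}
\newcommand{\mc}{\mathcal}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\asum}{\sideset{}{^{\ast}}\sum}

\begin{document}

\title{Counting non-residues in every short interval}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for almost all primes $p$, every interval of length $H\geq p^{\eps}$ contains at least $H/(\log p)^{O(1/\eps)}$ quadratic non-residues, wherever the interval lies. Burgess's theorem gives such a count only for exponents above $\tfrac14$. More generally, for almost all $p$ no non-principal character is nearly constant on any interval of length $p^\eps$, and a character of small prime power order takes each of its values many times in every such interval. The proofs are unconditional.
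\end{abstract}

\maketitle

\section{Introduction}

\subsection{Characters in arbitrary intervals}
For a non-principal character $\chi$ modulo a prime $p$, write
\[
S(\chi;M,H):=\sum_{M<n\leq M+H}\chi(n).
\]
It is conjectured that $S(\chi;M,H)=o(H)$, uniformly in $M$, as soon as $H\geq p^\eps$. Cancellation is known in three situations:
\begin{itemize}
\item \emph{Long intervals.} Burgess \cite{Bu1,Bu2} obtained it for all $M$ when $H\geq p^{1/4+\eps}$. Later refinements (see for instance \cite{KPT}) have kept the exponent $\frac14$.
\item \emph{Initial intervals.} Granville and Mangerel \cite{GM} tied the case $M=0$, and the improvement of the P\'olya--Vinogradov inequality, to the estimate $L(1+it,\chi)=o(\log q)$ for characters of conductor $q$ and bounded $t$. That estimate follows in the usual way from the recently announced zero-free half-plane $\mathrm{Re}(s)>\frac78$ \cite{OAI}.
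\item \emph{Typical intervals.} For each $p$, most values of $M$ give cancellation \cite{DE}. An interval that is fixed in advance contains its share of quadratic non-residues for most $p$; see \cite{KS,MSSX}.
\end{itemize}
None of these controls the \emph{worst} interval of length $p^\eps$ for a given prime. Vinogradov conjectured that even this interval contains a quadratic non-residue. Burgess \cite{Bu3} bounded the gaps between non-residues by $O(p^{1/4}\log p)$, and the Generalized Riemann Hypothesis is not known to lower this exponent. (The analogous barrier has been passed in $\mathbb F_q[T]$ for large $q$, by geometric methods \cite{SS}.) So uniformity in $M$ is the part of the conjectured extension of Burgess's theorem that the zeros of Dirichlet $L$-functions have not reached.

We show that for almost all primes the worst interval contains, up to a power of $\log p$, the expected number of non-residues.

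\begin{theorem}\label{thm:quad}
There is an absolute constant $C_0$ with the following property. Fix $0<\eps\leq\frac12$. For all but $O_\eps(Q^{1-\eps/2})$ primes $p\leq Q$, every set of $H\geq p^\eps$ consecutive integers contains at least
\[
\frac{H}{(\log p)^{C_0/\eps}}
\]
quadratic residues mod $p$, and at least that many quadratic non-residues.
\end{theorem}

Vinogradov's conjecture therefore holds for these primes, but the point of the theorem is the count. To get it by cutting the interval into pieces, one would need to bound all gaps between non-residues by a power of $\log p$. For comparison, the classical moment method gives no information about the worst $M$ when $\eps<\frac14$, because of the term $\sqrt p$ in Weil's bound.

Our main result treats all characters at once, whatever their order, and is uniform in the length of the interval.

\begin{theorem}\label{thm:all}
Fix $0<\delta<1$ and put $C=768/\delta^2$. Let $H=Q^\eps$ be an integer with $2\leq H\leq\sqrt Q$. For all but $O_\delta(Q/H^{1-\delta})$ primes $p\leq Q$ we have
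\[
\#\{M<n\leq M+H:\ \chi(n)\notin\{0,\zeta\}\}\geq\bigg\lfloor\frac{H}{(\log Q)^{2C/\eps}}\bigg\rfloor
\]
for every non-principal $\chi \pmod p$, every $\zeta$ with $|\zeta|=1$ and every integer $M$.
\end{theorem}

The bound is non-trivial once $\log H\geq (2C\log Q\log\log Q)^{1/2}$. It implies that short progressions generate the multiplicative group, and continue to do so after many terms have been deleted.

\begin{corollary}\label{cor:gen}
Let $p$ satisfy the conclusion of Theorem \ref{thm:all}. Take any arithmetic progression of $H$ terms in $\mathbb F_p$ with non-zero difference, and delete fewer than $\lfloor H(\log Q)^{-2C/\eps}\rfloor$ of its terms. The non-zero terms that remain generate $\mathbb F_p^\times$.
\end{corollary}

When the order of $\chi$ is a prime power we can count each value separately.

\begin{theorem}\label{thm:values}
Let $\delta,C,H,\eps$ be as in Theorem \ref{thm:all}, and let $K\geq2$ be an integer. For all but $O_\delta(Q/H^{1-\delta})$ primes $p\leq Q$ we have
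\[
\#\{M<n\leq M+H:\ \chi(n)=\zeta\}\geq\bigg\lfloor\frac{H}{(\log Q)^{KC/\eps}}\bigg\rfloor
\]
for every $\chi\pmod p$ whose order is a prime power $k\leq K$, every $k$th root of unity $\zeta$ and every integer $M$.
\end{theorem}

In particular, for almost all $p\leq Q$, every coset of the $k$th powers meets every interval of length $Q^\eps$, for all prime powers $k\leq \eps^2\log Q/(C\log\log Q)$.

These results fall short of the conjecture with which we began. We obtain neither cancellation nor a positive proportion, and we cannot remove the exceptional primes. The source of the logarithmic loss is identified at the end of section \ref{sec:smooth}.

\subsection{Isolated values of a character}
The theorems come from a statement about individual residue classes: with few exceptions, a non-residue is closely preceded by many other non-residues.

Call a set of integers $T$ \emph{$K$-admissible} mod $p$ if it has one of the forms
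\[
\{n:\ \chi(n)\notin\{0,\zeta\}\}\qquad\text{or}\qquad\{n:\ \chi(n)=\zeta\},
\]
where $\chi$ is a character mod $p$ and $|\zeta|=1$. In the second case we also require that $\chi^k$ is principal and $\zeta^k=1$ for some prime power $k\leq K$. If $T$ is $K$-admissible and $p\nmid a$ then $\{n: an\in T\}$ is also $K$-admissible.

\begin{proposition}\label{prop:main}
Let $Q$ be sufficiently large, let $K\geq2$ be an integer and let $1<L\leq\sqrt Q$. Put
\begin{equation}\label{eq:y}
y:=(\log Q)^{12\log Q/\log L},\quad\text{and suppose that}\quad y^{4K}\leq L.
\end{equation}
There is a set $\mc E$ of $O(QL^2)$ pairs $(p,x\bmod p)$ with the following property. If $y<p\leq Q$ is prime, $(p,x)\notin\mc E$, and $T$ is a $K$-admissible set mod $p$ containing $x$, then
\[
\sum_{\substack{1\leq h\leq L\\ x-h\in T}}\frac1h\geq y^{-2K-1}.
\]
The implied constant and the lower bound for $Q$ are absolute.
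\end{proposition}

Here is the idea for the Legendre symbol. Take many more than $y$ integers that are free of primes larger than $y$, all from one progression with difference $v$. By linear algebra, most of them can be multiplied by some of the earlier ones to give a square. If $s$ is such an integer and $s\equiv xv\pmod p$, we obtain a relation between the symbols of $x$ and of a few of the $x-h$. The relation was found without reference to $p$, so the large sieve shows that relations of this kind reach nearly all pairs $(p,x)$. When $L$ is a power of $Q$, the relations involve only $(\log Q)^{O(1)}$ shifts $h$. We prove that these shifts are well spread, so that some relation avoids any given sparse set.

Several ingredients have a history. Linnik \cite{Lin} combined the large sieve with smooth numbers to bound the least non-residue for almost all $p$. Finding squares among products of smooth numbers is the basis of factoring algorithms such as Dixon's \cite{Dix}. The closest use of that idea known to us is in the Erd\H os--Graham--Selfridge problem on square products from a short interval \cite{GSe}, especially the work of Bui, Pratt and Zaharescu \cite{BPZ}. Dilating one interval to produce many residue classes is Burgess's device, and our use of binomial coefficients for prime powers follows Frankl and Wilson \cite{FW}.

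In section \ref{sec:deduce} we deduce the theorems from Proposition \ref{prop:main}. Sections \ref{sec:smooth} and \ref{sec:diff} contain two lemmas on smooth numbers, and the proposition is proved in section \ref{sec:proof}. We do not use \cite{OAI}. Apart from the prime number theorem, we need only two forms of the large sieve \cite[Chapter 7]{IK}. For complex numbers $a_n$ supported on $1\leq n\leq N$,
\begin{align}
\sum_{p\leq D}\frac1p\sum_{b \bmod p}\bigg|p\sum_{n\equiv b \bmod p}a_n-\sum_n a_n\bigg|^2&\leq(N+D^2)\sum_n|a_n|^2,\label{eq:LS1}\\
\sum_{d\leq D}\ \asum_{\psi \bmod d}\bigg|\sum_n a_n\psi(n)\bigg|^2&\leq(N+D^2)\sum_n|a_n|^2,\label{eq:LS2}
\end{align}
where the star restricts the sum to primitive characters.

\section{From one sparse interval to many residue classes}\label{sec:deduce}

\subsection{The end of a sparse stretch}
We begin with a discrete form of Riesz's rising sun lemma.

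\begin{lemma}\label{lem:sun}
Let $T$ be a set of integers that is unbounded above. Let $M$ and $H\geq 2$ be integers, and suppose that $(M,M+H]$ contains fewer than $\eta H$ elements of $T$. Then there is $n_0\in T$ such that
\[
\sum_{\substack{1\leq m\leq H/2\\ n_0-m\in T}}\frac1m\leq2\eta(1+\log H).
\]
\end{lemma}

\begin{proof}
Let $n_1$ be the least element of $T$ exceeding $M+H$. Choose an integer $n^*\in[M,n_1-1]$ that maximizes
\[
\Phi(n):=2\eta(n-M)-\#\big(T\cap(M,n]\big).
\]
We have $\Phi(n^*)\geq\Phi(M+H)>\eta H$, and so $n^*>M+H/2$. The integer $n_0:=n^*+1$ lies in $T$, since otherwise we would have $n_0<n_1$ and $\Phi(n_0)>\Phi(n^*)$.

For each integer $1\leq N\leq H/2$, the inequality $\Phi(n^*)\geq\Phi(n^*-N)$ says that $n_0-m\in T$ for at most $2\eta N$ values of $m\in[1,N]$. Hence the $i$th smallest $m$ in our sum is at least $i/(2\eta)$, which gives the result.
\end{proof}

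\subsection{Deductions}

\begin{proof}[Proof of Theorems \ref{thm:all} and \ref{thm:values}]
For Theorem \ref{thm:all} take $K=2$. We may assume that $Q$ is large. Put $L:=H^{\delta/4}$, define $y$ by \eqref{eq:y}, and let
\[
\eta:=y^{-16K/\delta}=(\log Q)^{-KC/\eps}.
\]
There is nothing to prove if $\eta H<1$. Otherwise $y^{4K}\leq L$, so Proposition \ref{prop:main} applies and $H$ is large.

There are at most $\sqrt Q\leq Q/H$ primes $p\leq\sqrt Q$, and we discard them. Let $p>\sqrt Q$ be a prime for which the conclusion fails, and note that $p>H>y$. Then there is a non-empty $K$-admissible set $T$ mod $p$ that has fewer than $\eta H$ elements in some interval $(M,M+H]$. Take $n_0\in T$ from Lemma \ref{lem:sun}. Since $n_0\in T$ we have $p\nmid n_0$.

Let $A:=H/(4L)$. For each prime $a\in(A,2A]$ define $x_a$ by $ax_a\equiv n_0\pmod p$, and put $T_a:=\{n:an\in T\}$. The classes $x_a$ are distinct, because $2A<p$. The set $T_a$ is $K$-admissible and contains $x_a$, and $x_a-h\in T_a$ exactly when $n_0-ah\in T$.

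As $L\leq H^{1/4}$ we have $A^2>H/2$, so each $m\leq H/2$ is divisible by at most one of our primes $a$. Writing $m=ah$, we obtain
\[
\sum_a\ \sum_{\substack{1\leq h\leq L\\ x_a-h\in T_a}}\frac1h\leq2A\sum_{\substack{1\leq m\leq H/2\\ n_0-m\in T}}\frac1m\ll A\eta\log H.
\]
There are $\gg A/\log H$ primes $a$. For at least half of them the inner sum on the left is therefore $O(\eta(\log H)^2)$. This is less than $y^{-2K-1}$, since $\eta\leq y^{-16K}$ and $y\geq(\log Q)^{24}$. For these $a$ we must have $(p,x_a)\in\mc E$.

Thus each prime for which the conclusion fails occurs in $\gg H/(L\log H)$ of the pairs in $\mc E$. The number of such primes is
\[
\ll\frac{QL^3\log H}{H}\ll_\delta\frac{Q}{H^{1-\delta}}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:quad}]
By a dyadic decomposition it is enough to consider $Q/2<p\leq Q$, with $Q$ large in terms of $\eps$. Apply Theorem \ref{thm:values} with $\delta=\frac12$, $K=2$ and length $H_0:=\lfloor(Q/2)^\eps\rfloor\geq Q^{\eps/2}$. Apart from $O(Q^{1-\eps/2})$ primes, every interval of length $H_0$ contains at least $\frac12H_0(\log Q)^{-4C/\eps}$ residues and at least that many non-residues. An interval of length $H\geq p^\eps$ contains at least $H/(2H_0)$ disjoint intervals of length $H_0$. So we may take $C_0=5C$.
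\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:gen}]
Write the progression as $\{d n: M<n\leq M+H\}$. If the remaining non-zero terms lie in a proper subgroup, then some non-principal $\chi$ equals $1$ on all of them. Every $n$ with $\chi(n)\notin\{0,\overline\chi(d)\}$ must then have been deleted, contrary to Theorem \ref{thm:all}.
\end{proof}

\section{Multiplicative functions on smooth numbers}\label{sec:smooth}

\subsection{The set-up}
From now on $Q,K,L,y$ are as in Proposition \ref{prop:main}, so that $(\log Q)^{24}\leq y\leq Q^{1/16}$. Let $u$ be the least even integer for which $X:=y^u\geq Q^2$. Then
\begin{equation}\label{eq:X}
Q^2\leq X\leq Q^3,\qquad L\leq X^{1/4},\qquad u\leq\frac{3\log Q}{\log y}=\frac{\log L}{4\log\log Q}.
\end{equation}
Let $\mc P$ be the set of primes in $(y/2,y]$ and let $r:=|\mc P|$, so that $r\geq y/(3\log y)$. We have
\begin{equation}\label{eq:B}
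B:=\frac{uy}{r}\leq3\log X\leq(\log Q)^2,\qquad \frac{2u^2}{r}=\frac{2uB}{y}\leq\frac1{\sqrt y}.
\end{equation}

For $0\leq j\leq u$, let $\nu_j(n)$ be the probability that $j$ primes, chosen independently and uniformly from $\mc P$, have product $n$. Unique factorization gives
\begin{equation}\label{eq:nuj}
\nu_j(n)\leq j!/r^j\leq(B/y)^j.
\end{equation}
Write $\nu:=\nu_u$, and let $\mc S\subset[1,X]$ be its support. By \eqref{eq:X} and \eqref{eq:B} we have $B^u\leq L^{1/2}$, and so
\begin{equation}\label{eq:numax}
\nu(s)\leq L^{1/2}/X\quad\text{for all } s.
\end{equation}

\subsection{First occurrences}
Let $\Gamma\cong\mathbb Z^r$ be the subgroup of $\mathbb Q^\times$ generated by $\mc P$. Let $\mc U$ be the family of all sets of the forms
\[
\{s\in\mc S:\ f(s)\neq\zeta\}\qquad\text{and}\qquad\{s\in\mc S:\ f(s)=\zeta\},
\]
where $f$ is a homomorphism from $\Gamma$ to the unit circle and $|\zeta|=1$. In the second case we require that $f^k=1$ and $\zeta^k=1$ for some prime power $k\leq K$.

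Given $\Sigma\subset\mc S$, we say that $s\in\Sigma$ is \emph{new in $\Sigma$} if it is the least element of $\Sigma\cap U$ for some $U\in\mc U$.

\begin{lemma}\label{lem:new}
Every non-empty $\Sigma\subset\mc S$ has at most $y^K$ new elements.
\end{lemma}

\begin{proof}
We first count the elements that are new because of a set of the first form. Let $s_0:=\min\Sigma$. For $s\in\Sigma$ let $\Lambda(s)\subset\mathbb Z^r$ be the lattice generated by the exponent vectors of the ratios $s'/s_0$ with $s'\in\Sigma$ and $s'\leq s$. These vectors have length at most $2u$. If $s>s_0$ is the least element of $\Sigma$ with $f(s)\neq\zeta$, then $f$ is trivial on the preceding lattice but not on $\Lambda(s)$. So the lattice grows at $s$.

Consider the covolume of $\Lambda(s)$ in its real span. It starts at $1$, and it never falls below $1$ because its square is a positive integer. At most $r$ steps increase the rank, and each of them multiplies the covolume by at most $2u$. Every other step at which the lattice grows divides the covolume by at least $2$. Sets of the first form therefore account for at most
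\[
1+r+r\log(2u)/\log 2\leq y^2/2
\]
new elements.

Now fix a power $k\leq K$ of a prime $q$, and let $U=\{s:f(s)=\zeta\}$ with $f^k=1$ and $\zeta^k=1$. Write $s=\prod_{\ell\in\mc P}\ell^{\alpha_\ell}$. There are integers $c_0,c_\ell\geq0$ such that $s\in U$ exactly when $c_0+\sum_\ell c_\ell\alpha_\ell\equiv-1\pmod k$. By Lucas's theorem, the function
\[
F_U(s):=\binom{c_0+\sum_\ell c_\ell\alpha_\ell}{k-1}\bmod q
\]
is non-zero exactly on $U$. The binomial coefficient is an integer-valued polynomial of degree at most $k-1$ in the $\alpha_\ell$. It is thus an integer combination of the products $\prod_\ell\binom{\alpha_\ell}{i_\ell}$ with $\sum_\ell i_\ell\leq k-1$. So all the functions $F_U$ for this $k$ lie in one $\mathbb F_q$-vector space of dimension at most $(r+1)^{k-1}$.

Suppose that $s_1<\dots<s_n$, where $s_i=\min(\Sigma\cap U_i)$ and the $U_i$ are sets of this kind. The matrix $(F_{U_i}(s_j))$ is triangular with non-zero diagonal, so $n\leq(r+1)^{k-1}$. Summing over $k\leq K$, sets of the second form account for at most $2(r+1)^{K-1}\leq y^K/2$ new elements.
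\end{proof}

Lemma \ref{lem:new} is where the power of $\log Q$ in our theorems is lost. It applies to every multiplicative function, including one that is $-1$ at a single prime of $\mc P$ and $1$ at the others. Such a function is negative on a set of $\nu$-measure at most $u/r$. So a positive proportion cannot be expected from an argument that treats all $f$ alike.

\section{Differences of smooth numbers}\label{sec:diff}

The next lemma will show that our relations do not concentrate on a sparse set of shifts.

\begin{lemma}\label{lem:diff}
Let $\mc T$ be a set of integers in $[1,L]$ and put $\sigma:=\sum_{h\in\mc T}1/h$. Then
\[
\sum_{h\in\mc T}\ \sum_{s\equiv s'\bmod h}\nu(s)\nu(s')\ll\sigma^{1/2}(\log Q)^4.
\]
\end{lemma}

\begin{proof}
For a Dirichlet character $\psi$ and an integer $d\geq1$ put
\[
\beta(\psi):=\frac1r\sum_{\ell\in\mc P}\psi(\ell),\qquad b(d):=\asum_{\psi\bmod d}|\beta(\psi)|^u.
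\]
Note that $b(1)=1$ and $\beta(\psi)^i=\sum_n\nu_i(n)\psi(n)$. For $1\leq i\leq u/2$ we have $|\beta(\psi)|^u\leq|\beta(\psi)|^{2i}$, so \eqref{eq:LS2} and \eqref{eq:nuj} give
\[
\sum_{d\leq y^{i/2}}b(d)\leq2y^i\sum_n\nu_i(n)^2\leq2B^i.
\]
Since $L\leq y^{u/4}$ and $B\leq y^{1/12}$, it follows that
\begin{equation}\label{eq:bsum}
\sum_{d\leq L}\frac{b(d)}{\sqrt d}\leq\sum_{i=1}^{u/2}\frac{2B^i}{y^{(i-1)/4}}\ll B\leq(\log Q)^2.
\end{equation}

Next we pass to imprimitive characters. The primes of $\mc P$ exceed $\sqrt y$, so an integer up to $L$ has at most $u/2$ prime factors in $\mc P$, counted with multiplicity. If $\psi$ has modulus $m\leq L$ and is induced by the primitive character $\psi^*$, we therefore have $|\beta(\psi)|\leq|\beta(\psi^*)|+u/r$. When $|\beta(\psi^*)|\geq u^2/r$ this gives $|\beta(\psi)|^u\leq e|\beta(\psi^*)|^u$. Otherwise \eqref{eq:B} gives $|\beta(\psi)|^u\leq y^{-u/2}\leq1/m$. Hence
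\begin{equation}\label{eq:imprim}
\sum_{\psi\bmod m}|\beta(\psi)|^u\leq1+e\sum_{d\mid m}b(d)\leq4\sum_{d\mid m}b(d).
\end{equation}

Now let $s,s'\in\mc S$ with $s\equiv s'\pmod h$, and put $g:=(s,h)=(s',h)$. Write $s=gt$, $s'=gt'$ and $h=gm$, so that $t\equiv t'\pmod m$ and $(tt',m)=1$. The integer $g$ is a product of $j\leq u/2$ primes of $\mc P$. By choosing which $j$ of the $u$ random primes make up $g$, we see that
\[
\nu(gt)\leq\binom uj\nu_j(g)\,\nu_{u-j}(t).
\]
By orthogonality, \eqref{eq:imprim} and the bound $m/\phi(m)\ll\log Q$,
\[
\sum_{\substack{t\equiv t'\bmod m\\ (tt',m)=1}}\nu_{u-j}(t)\nu_{u-j}(t')=\frac1{\phi(m)}\sum_{\psi\bmod m}|\beta(\psi)|^{2(u-j)}\ll\frac{\log Q}m\sum_{d\mid m}b(d).
\]
The sum in the lemma is therefore
\begin{equation}\label{eq:total}
\ll\log Q\sum_{0\leq j\leq u/2}\binom uj^2\sum_g\nu_j(g)^2\sum_{d\leq L}b(d)\sum_{\substack{m:\ d\mid m\\ gm\in\mc T}}\frac1m.
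\end{equation}
The innermost sum is at most $g\sigma$, and it is also at most $(1+\log L)/d$. Taking the geometric mean, it is $\ll(g\sigma\log Q/d)^{1/2}$. Moreover, by \eqref{eq:nuj} and \eqref{eq:B},
\[
\sum_{j}\binom uj^2\sum_g\nu_j(g)^2\sqrt g\leq\sum_{j\geq0}\frac1{j!}\bigg(\frac{u^2\sqrt y}{r}\bigg)^j\leq e.
\]
Inserting these two bounds and \eqref{eq:bsum} into \eqref{eq:total} gives $O(\sigma^{1/2}(\log Q)^{7/2})$.
\end{proof}

\section{Relations modulo many primes}\label{sec:proof}

In this section we prove Proposition \ref{prop:main}.

\subsection{A random progression}
Put $V:=X/L$ and $W:=\lceil8y^K\rceil$, so that $V>Q$ and $W\leq9L^{1/4}$. Let $\mc V$ be the set of primes in $(V,2V]$, and write $\nu(c;v):=\sum_{s\equiv c\bmod v}\nu(s)$. We make three random choices in turn:
\begin{itemize}
\item a prime $v$, uniformly from $\mc V$;
\item a residue class $c\bmod v$, with probability $\nu(c;v)$;
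\item integers $s_1,\dots,s_W$, independently, from $\nu$ conditioned on the class $c\bmod v$.
\end{itemize}
The joint distribution is unchanged when the $s_i$ are permuted, and for each fixed $v$ the integer $s_1$ has distribution $\nu$.

Call the class $c$ \emph{heavy} if $\nu(c;v)\geq1/(8v)$. The chosen class fails to be heavy with probability at most $\frac18$. For all $s,s'$ we have
\begin{equation}\label{eq:pair}
\PP(c\text{ is heavy},\ s_1=s,\ s_2=s'\mid v)\leq16V\nu(s)\nu(s').
\end{equation}
We shall work with the events
\begin{align*}
G_0&:=\{c\text{ is heavy, and }s_1\text{ is not new in }\{s_1,\dots,s_W\}\},\\
G_h&:=\{c\text{ is heavy, and }s_2=s_1-hv\}\qquad(1\leq h\leq L).
\end{align*}

\begin{lemma}\label{lem:events}
We have $\PP(G_0)\geq\frac58$. For every set $\mc T$ of integers in $[1,L]$,
\[
\sum_{h\in\mc T}\PP(G_h)\ll(\log Q)^5\bigg(\sum_{h\in\mc T}\frac1h\bigg)^{1/2}.
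\]
\end{lemma}

\begin{proof}
By \eqref{eq:pair} and \eqref{eq:numax}, the probability that $c$ is heavy and $s_1=s_j$ for some $j>1$ is at most
\[
16VW\cdot L^{1/2}/X\leq144L^{-1/4}\leq\tfrac18.
\]
By Lemma \ref{lem:new}, there are at most $y^K$ indices $i$ for which $s_i$ is new in $\{s_1,\dots,s_W\}$ and differs from all the other $s_j$. By symmetry, the probability that $1$ is such an index is at most $y^K/W\leq\frac18$. Allowing also for classes that are not heavy, we get $\PP(G_0)\geq1-\frac38$.

For fixed $h\geq1$, a pair $(s,s')$ satisfies $s'=s-hv$ for at most one $v$. So \eqref{eq:pair} gives
\[
\PP(G_h)\leq\frac{16V}{|\mc V|}\sum_{s\equiv s'\bmod h}\nu(s)\nu(s').
\]
Since $V/|\mc V|\ll\log Q$, the second claim follows from Lemma \ref{lem:diff}.
\end{proof}

\subsection{Reduction modulo $p$}

\begin{proof}[Proof of Proposition \ref{prop:main}]
For a prime $p\leq Q$ and a class $x\bmod p$, let $R_{p,x}$ be the event that $s_1\equiv xv\pmod p$. For $0\leq h\leq L$ put
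\[
\Delta_h(p,x):=p\,\PP(G_h\cap R_{p,x})-\PP(G_h).
\]
Fix $h$ and $v$, and apply \eqref{eq:LS1} with $N=X$, $D=Q$ and $a_n=\PP(G_h,\ s_1=n\mid v)$. We have $0\leq a_n\leq\nu(n)\leq L^{1/2}/X$. As $v$ is a prime larger than $Q$, the map $x\mapsto xv$ permutes the classes mod $p$. Hence
\[
\sum_{p\leq Q}\frac1p\sum_{x\bmod p}\big|p\,\PP(G_h\cap R_{p,x}\mid v)-\PP(G_h\mid v)\big|^2\leq2L^{1/2}\,\PP(G_h\mid v).
\]
We average over $v$, using the Cauchy--Schwarz inequality, and then sum over $h$. The events $G_h$ with $h\geq1$ are disjoint, so
\begin{equation}\label{eq:variance}
\sum_{p\leq Q}\frac1p\sum_{x\bmod p}\ \sum_{0\leq h\leq L}\Delta_h(p,x)^2\leq4L^{1/2}.
\end{equation}
Let $\mc E$ be the set of pairs $(p,x)$ for which the innermost sum exceeds $1/(64W^2L)$. By \eqref{eq:variance},
\[
|\mc E|\leq256\,QW^2L^{3/2}\ll QL^2.
\]
For $(p,x)\notin\mc E$, another use of Cauchy--Schwarz gives
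\begin{equation}\label{eq:small}
|\Delta_0(p,x)|\leq\frac18\qquad\text{and}\qquad W\sum_{1\leq h\leq L}|\Delta_h(p,x)|\leq\frac18.
\end{equation}

Now suppose that $y<p\leq Q$ and $(p,x)\notin\mc E$. Let $T$ be a $K$-admissible set mod $p$ that contains $x$, defined by $\chi$ and $\zeta$, and put
\[
\mc T:=\{1\leq h\leq L:\ x-h\in T\}.
\]
Consider any outcome in $G_0\cap R_{p,x}$. Let $\bar v$ be an inverse of $v$ mod $p$, and let $U:=\{s\in\mc S:\ s\bar v\in T\}$. Since $p>y$, the character $\chi$ does not vanish on $\mc P$ and so defines a homomorphism on $\Gamma$. Thus $U\in\mc U$, with $f=\chi$ and with $\zeta\chi(v)$ in place of $\zeta$.

We have $s_1\in U$, because $s_1\bar v\equiv x\pmod p$. As $s_1$ is not new, there is an index $j$ with $s_j\in U$ and $s_j<s_1$. The two integers are congruent mod $v$, so $s_j=s_1-hv$ for some integer $h$ with $1\leq h\leq X/V=L$. Then $s_j\bar v\equiv x-h\pmod p$, which shows that $h\in\mc T$.

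So on $G_0\cap R_{p,x}$ the class $c$ is heavy and $s_j=s_1-hv$ for some $j\geq2$ and some $h\in\mc T$. By the symmetry between $s_2,\dots,s_W$,
\[
\PP(G_0\cap R_{p,x})\leq W\sum_{h\in\mc T}\PP(G_h\cap R_{p,x}).
\]
We multiply by $p$, and use \eqref{eq:small} and the first part of Lemma \ref{lem:events}, to get
\[
\frac58-\frac18\leq W\sum_{h\in\mc T}\PP(G_h)+\frac18.
\]
The second part of Lemma \ref{lem:events} now yields
\[
\sum_{h\in\mc T}\frac1h\gg\frac1{W^2(\log Q)^{10}}\gg y^{-2K-5/12},
\]
since $y\geq(\log Q)^{24}$. For large $Q$ the sum is therefore at least $y^{-2K-1}$.
\end{proof}

\end{document}
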